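\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Definition}[Proposition]{Definition}
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Theorem}[Proposition]{Theorem}
\DeclareMathOperator{\Curv}{Curv}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cof}{cof}
\newcommand{\R}{\mathbb{R}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\G}{\overline{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SO}{\mathrm{SO}}

\title{Kinematic formulas for compact sets of finite total curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We single out a class of compact subsets of $\R^n$ by one condition on their cohomology: the mean total Betti number of the part of the set lying in a small random spherical cap is at most of the order of the volume of the cap. No regularity is assumed. We prove that every such set has a normal cycle, that the class is closed under generic intersections, and that the local kinematic formulas of all flat isotropic spaces, in particular the hermitian ones, hold on it. The class contains the sets of positive reach, the WDC sets, the definable sets, and every decreasing intersection of smooth domains with bounded absolute curvature integrals.
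\end{abstract}

\maketitle

\section{Introduction}

Let $G\subset \SO(n)$, $n\geq 2$, be a closed subgroup which is transitive on the unit sphere, and let $\G=G\ltimes\R^n$. Choose a basis $\Phi_1,\ldots,\Phi_d$ of the space $\Curv^G$ of $\G$-invariant smooth curvature measures. For convex bodies $X,Y$ and Borel sets $\beta_1,\beta_2$ one has the local kinematic formulas \cite{fu90,fpr}
\begin{equation}\label{eq_kin}
\int_{\G}\Phi_j(X\cap gY,\beta_1\cap g\beta_2)\,dg=\sum_{k,l}c^j_{k,l}\,\Phi_k(X,\beta_1)\,\Phi_l(Y,\beta_2).
\end{equation}
In the hermitian case the constants were computed by Bernig, Fu and Solanes \cite{bfs}, who later encoded them in the algebra of dual curvature measures \cite{bfs_dual}. This paper is about the other half of the statement: for which sets $X,Y$ is \eqref{eq_kin} true?

The question goes back to Federer \cite{federer}, who introduced sets of positive reach in order to treat convex bodies and submanifolds together. Z\"ahle \cite{zahle} and Fu \cite{fu90,fu94} recast it in terms of the normal cycle, and it is the subject of Fu's survey \cite{fu_reg}. Two large families of singular sets have been treated since. Subanalytic and definable sets are covered by \cite{fu94,broecker_kuppe,bernig_def}. WDC sets, which are weakly regular sublevel sets of differences of convex functions, received normal cycles from Pokorn\'y and Rataj \cite{pr} and kinematic formulas from Fu, Pokorn\'y and Rataj \cite{fpr}. We refer to \cite{rz} for an account which also covers certain Lipschitz manifolds. Neither family contains the other, and in both of them the sets are presented by functions of a special kind.

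We work instead with a condition on the topology of the set. For a locally compact space $A$ let $b(A)\in[0,\infty]$ be the total dimension of its rational cohomology with compact supports. Let $B$ be the closed unit ball, and let
\[
\Lambda_\delta:=\{x\in B: x_n>1-\delta^2\}
\]
be the cap of height $\delta^2$ without its base. Its volume is of order $\delta^{n+1}$.

\begin{Definition}\label{def_m}
The total curvature of a compact set $X\subset\R^n$ is
\[
\m(X):=\liminf_{\delta\to0}\m_\delta(X),\qquad \m_\delta(X):=\delta^{-n-1}\int_{\G}b(X\cap g\Lambda_\delta)\,dg .
\]
\end{Definition}

Since the cap is a body of revolution, $\m$ does not depend on $G$. A cap contained in $X$ contributes nothing. Our first main theorem says that this single number controls all curvatures of $X$. Here and below, $C$ and $c$ denote positive constants which depend only on $n$ and on the radius of a ball about the origin containing the given sets.

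\begin{Theorem}\label{mainthm_cycle}
Every compact set $X\subset\R^n$ of finite total curvature has a normal cycle. That is, there is a unique integral Legendrian cycle $N(X)$ which computes $\chi(X\cap H)$ for almost all half-spaces $H$, in the sense of \eqref{eq_half} below. Its mass is at most $C\m(X)$.
\end{Theorem}

In particular, every smooth valuation and every smooth curvature measure can be evaluated at $X$. The second main theorem is the following.

\begin{Theorem}\label{mainthm_kin}
Let $X,Y\subset\R^n$ be compact sets of finite total curvature. Then
\[
\int_{\G}\m(X\cap gY)\,dg\leq C\m(X)\m(Y).
\]
Hence $X\cap gY$ has finite total curvature for almost all $g\in\G$. Moreover, the local kinematic formulas \eqref{eq_kin} hold for $X$ and $Y$.
\end{Theorem}

Thus the formulas encoded in \cite{bfs_dual} apply to all compact subsets of hermitian space with finite total curvature, and they may be iterated. The hypothesis is also necessary in the following sense. By \eqref{eq_caps} and Proposition \ref{prop_lip}, $\m(X)$ is finite if and only if $\int b(X\cap g(K\setminus K'))\,dg$ is bounded by a constant times the Hausdorff distance of $K$ and $K'$, for all convex bodies $K'\subset K\subset B$.

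The third theorem gives a criterion in classical terms. For a compact domain $D$ with $C^2$ boundary and principal curvatures $k_i$, put $\tau(D):=\int_{\partial D}\prod_i(1+k_i^2)^{1/2}$.

\begin{Theorem}\label{mainthm_examples}
If $X$ is the intersection of a decreasing sequence of compact $C^2$ domains $X_j$, then $\m(X)\leq C\liminf\tau(X_j)$. In particular, the following compact sets have finite total curvature:
\begin{enumerate}
\item WDC sets, and hence sets of positive reach;
\item sets definable in an o-minimal structure, and hence subanalytic sets;
\item star-shaped domains with a positive radial function in $W^{2,n-1}(S^{n-1})$.
\end{enumerate}
\end{Theorem}

Nothing is assumed about the topology of the $X_j$. Small holes may disappear in the limit, and then $N(X)$ is not the limit of the cycles $N(X_j)$. In (3), for $n\geq3$, the gradient of the radial function may be unbounded on every open set.

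The proofs rest on an inequality for pairs of arbitrary compact sets, Theorem \ref{thm_basic}. It takes the place of the transversality arguments of earlier proofs, which need the set of all normals to be small. Several ideas come from elsewhere. Measuring curvature by cohomology goes back to Chern, Lashof and Kuiper \cite{kuiper}. The caps detect the microsupport of Kashiwara and Schapira \cite{ks} at scale $\delta$, and the vanishing argument in Lemma \ref{lemma_local} is an elementary form of Tamarkin's use of convolution and torsion \cite{tamarkin}. Counting persistent classes locally and adding up the counts appears in \cite{coarse}. Persistence was combined with kinematic formulas by Cohen-Steiner and Commaret \cite{csc} to prove stability of intrinsic volumes.

We treat only flat spaces, and we do not study the behaviour of $\m$ under diffeomorphisms. Nor do we claim that every set with a normal cycle has finite total curvature.

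\section{Background and notations}

Haar measure on $\G$ is the product of the probability measure on $G$ and Lebesgue measure. We write $g=(k,z)$ for the motion $x\mapsto kx+z$. A convex body $K$ is a non-empty compact convex set, $h_K$ is its support function, and $K_\rho:=K+\rho B$. We call $K$ \emph{round} if its boundary is smooth and positively curved.

\subsection*{Cohomology}
All spaces are locally closed subsets of euclidean spaces, and $H_c$ is the direct sum of the rational sheaf cohomology groups with compact supports. A proper map of closed pairs $(A,A')\to(E,E')$ induces a map $H_c(E\setminus E')\to H_c(A\setminus A')$, which depends only on its proper homotopy class. We use exact sequences of triples, the K\"unneth formula, continuity under decreasing intersections of compact pairs, and two consequences of the Leray spectral sequence \cite{bredon,ks}. A proper surjection with convex fibers induces an isomorphism on $H_c$. If all fibers of a map have $H_c=0$, then so does its domain. Continuity, applied to unions of dyadic cubes, shows that the dimensions and ranks below are Borel functions of all parameters.

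For compact sets $A_0\subset A_1\subset A_2\subset A_3$ we have
\begin{equation}\label{eq_four}
b(A_1\setminus A_0)\leq b(A_2\setminus A_0)+b(A_3\setminus A_1).
\end{equation}
Indeed, the kernel of $H_c(A_1\setminus A_0)\to H_c(A_3\setminus A_1)$ is the image of $H_c(A_3\setminus A_0)$, and the latter map factors through $H_c(A_2\setminus A_0)$.

\begin{Lemma}\label{lemma_bars}
Let $f$ be a continuous function on a compact space $Z$ and $Z_t:=\{f\leq t\}$. Let $r_\eps(t)$ be the rank of $H_c(Z_{t+3\eps}\setminus Z_{t+\eps})\to H_c(Z_{t+2\eps}\setminus Z_t)$. Then, for $s<s'$,
\[
b(Z_{s'}\setminus Z_s)\leq\liminf_{\eps\to0}\frac2\eps\int_s^{s'}r_\eps(t)\,dt .
\]
\end{Lemma}

\proof
Put $V_t:=H_c(Z_t)$. The left hand side is the sum of the dimensions of the kernel and the cokernel of $V_{s'}\to V_s$. Let $U$ be a finite-dimensional subspace either of the kernel or of a complement of the image.

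Let $t_j=t_0+j\eps$ with $s\leq t_0<s+\eps$, and let $N$ be the first index with $t_N\geq s'$. Like every finite sequence of linear maps, $V_{t_0}\leftarrow\cdots\leftarrow V_{t_{N+1}}$ is a direct sum of one-dimensional sequences, each supported on an interval of indices $[i,i']$. Let $0\leq j\leq N-2$. By the exact sequences of the pairs, $r_\eps(t_j)$ is at least the number of intervals with $i=j+2<i'$. It is also at least the number of intervals with $i<i'=j+1$.

Let $\eps$ be small, and use continuity of cohomology. In the first case, $U$ lifts to a subspace of $V_{t_{N+1}}$ which injects into $V_{t_N}$ and vanishes in $V_{t_1}$. So at least $\dim U$ intervals satisfy $2\leq i\leq N<i'$. In the second case, $U$ lifts to a subspace of $V_{t_1}$ which injects into $V_{t_0}$ modulo the image of $V_{t_N}$. So at least $\dim U$ intervals satisfy $i=0<i'<N$. In both cases $\dim U\leq\sum_{j=0}^{N-2}r_\eps(t_j)$. Now average over $t_0$.
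\endproof

It is convenient to allow multiplicities. A \emph{space over $\R^n$} is a space $X$ with a continuous map $x\mapsto\bar x$ to $\R^n$. It is compact unless stated otherwise. We put $X[A]:=\{x:\bar x\in A\}$ and $b_X(A):=b(X[A])$, and we define $\m_\delta$ and $\m$ using $b_X(g\Lambda_\delta)$. By $X\oplus Y$ and $X\ominus Y$ we denote the product $X\times Y$ with the maps $\bar x+\bar y$ and $\bar x-\bar y$. For convex bodies $K$ and $A'\subset A$, projection to $X$ has convex fibers and gives
\begin{equation}\label{eq_mink}
b_{X\ominus K}(A\setminus A')=b_X\big((A+K)\setminus(A'+K)\big).
\end{equation}

\subsection*{Legendrian cycles}
Let $\pi:S\R^n=\R^n\times S^{n-1}\to\R^n$ be the projection and $\alpha=u\cdot dx$. A \emph{Legendrian cycle} is a compactly supported closed $(n-1)$-current $T$ of finite mass on $S\R^n$ which annihilates the multiples of $\alpha$, and hence those of $d\alpha$. It is \emph{integral} if it is integer rectifiable. The normal cycle $N(K)$ of a convex body is an example.

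If $T$ is integral, then for almost all $u$ its slice over $u$ is a finite sum $\sum m_i\delta_{(x_i,u)}$ with $m_i\in\mathbb Z$. Put $E_T(u):=\sum m_i\delta_{u\cdot x_i}$. For instance $E_{N(K)}=\delta_{h_K}$. Fu's uniqueness theorem states that an integral Legendrian cycle is determined by $E_T$; see \cite[Section 3]{fu94} and \cite{bernig_supp}. We say that $T$ is the normal cycle of $X$ if
\begin{equation}\label{eq_half}
\chi\big(X[\{x: u\cdot x\geq t\}]\big)=E_T(u)\big([t,\infty)\big)\quad\text{for almost all }(u,t).
\end{equation}
The known normal cycles of WDC sets and of definable sets have this property.

A smooth curvature measure is given by forms $\omega\in\Omega^{n-1}(S\R^n)$ and $\eta\in\Omega^n(\R^n)$, as $\Phi(X,\beta)=\int_{N(X)\cap\pi^{-1}\beta}\omega+\int_{X\cap\beta}\eta$. For $\beta=\R^n$ one obtains a smooth valuation $\mu$. Since $\eta$ is exact, we may then assume that $\mu(K)=N(K)(\omega)$. Adding a multiple of $\alpha$ to $\omega$, we may also assume that $d\omega$ is a multiple of $\alpha$. If such a $\mu$ vanishes on all convex bodies in an open ball, then $\omega$ is exact over this ball \cite{bb}. Hence $\mu(T):=T(\omega)$ is well defined for Legendrian cycles $T$. It depends only on the values of $\mu$ on convex bodies in an open ball containing $\pi(\operatorname{spt}T)$. Smooth valuations form a Fr\'echet space $\mathcal V$, a quotient of $\Omega^{n-1}(S\R^n)$.

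We recall the Minkowski sum of integral Legendrian cycles $T,T'$, cf.\ \cite{bernig_supp}. The manifold $\{(x,u,y,v,k): k\in G,\ u=kv\}$ is a bundle with compact fibers over $S\R^n\times S\R^n$. Pull back $T\times T'$ to it, slice by $k$, and push forward by $(x+ky,u)$. For almost all $k$ this gives an integral cycle $T*kT'$. It is Legendrian because $u\cdot(dx+k\,dy)=u\cdot dx+v\cdot dy$. Slicing over $(k,u)$ is the same as slicing $T\times T'$ over $(u,v)$. Hence, with suitable orientations,
\begin{equation}\label{eq_conv}
E_{T*kT'}(u)=E_T(u)*E_{T'}(k^{-1}u).
\end{equation}
Given $\sigma\in C_c^\infty(\G)$, let $\theta_k$ be the primitive of $\sigma(k,z)\,dz$ given by the Poincar\'e lemma. Fiber integration yields a smooth form $\Omega_\sigma$ on $S\R^n\times S\R^n$, depending linearly and continuously on $\sigma$, with
\begin{equation}\label{eq_Omega}
\int_G(T*kT')(\pi^*\theta_k)\,dk=(T\times T')(\Omega_\sigma).
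\end{equation}
For convex bodies we have $N(P)*kN(-K)=N(P-kK)$ by uniqueness. Therefore
\[
\nu_\sigma^K(P):=\int_{\G}\sigma(g)\chi(P\cap gK)\,dg=(N(P)\times N(-K))(\Omega_\sigma)
\]
is a smooth valuation, which depends continuously on $K$. The Alesker product on $\mathcal V$ is continuous and commutative, and on convex bodies $P$ it satisfies \cite{alesker_fu,fu16}
\begin{equation}\label{eq_product}
(\nu_\sigma^K\cdot\mu)(P)=\int_{\G}\sigma(g)\mu(P\cap gK)\,dg .
\end{equation}

Let $T$ be a Legendrian cycle and let $K$ be round. Put
\[
p_K(x,u):=x+\nabla h_K(u),\qquad \varkappa_K:=\tfrac1{(n-1)!}\det(u,dp_K,\ldots,dp_K).
\]
Let $\gamma_K$ be the signed measure $T\llcorner\varkappa_K$. Let $\phi_K$ be the compactly supported BV function on $\R^n$ whose boundary, as an $n$-current, is $p_{K*}T$. If $T=N(P)$ with $P$ convex, then $\phi_K=\mathbf 1_{P+K}$.

\begin{Lemma}\label{lemma_phi}
\begin{enumerate}
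\item $D\phi_K=-p_{K*}(u\,\gamma_K)$.
\item If $h_K+t\psi$, $0\leq t\leq1$, are support functions of round bodies $K^t$, then $\phi_{K^1}-\phi_{K^0}=\int_0^1p_{K^t*}(\psi\,\gamma_{K^t})\,dt$.
\item At each point, the forms $\varkappa_K$ span the $(n-1)$-covectors modulo $\alpha$ and $d\alpha$.
\item $\nu_\sigma^K(T)=\int\sigma(k,z)\phi_{-kK}(z)\,dz\,dk$.
\item The valuations $\nu_\sigma^K$ span a dense subspace of $\mathcal V$.
\end{enumerate}
\end{Lemma}

\proof
We have $u\cdot dp_K=\alpha$. Hence, modulo $\alpha$, the form $\iota_V dz$ pulls back to $(V\cdot u)\varkappa_K$, and the homotopy $p_{K^t}$ pulls $dz$ back to $\psi\,dt\wedge\varkappa_{K^t}$. This gives (1) and (2).

On the contact plane $u^\perp\oplus u^\perp$ we have $\varkappa_K=\det(dx+A\,du)$, where $A$ is an arbitrary positive definite matrix. These covectors correspond to an open set of Lagrangian planes, so they span the primitive covectors. This proves (3). In (4), both sides are given by smooth forms, and they agree on convex bodies.

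A continuous functional on $\mathcal V$ is a Legendrian cycle with distributional coefficients, and (2) and (4) remain valid for it. If it annihilates all $\nu_\sigma^K$, then all $\phi_K$ vanish. By (2), $p_{K*}(\psi\gamma_K)=0$ for all $\psi$. Since $(p_K,u)$ is a diffeomorphism, $\gamma_K=0$. Now (3) and the Hahn--Banach theorem give (5).
\endproof

\section{The basic inequality}

The aim of this section is the following estimate, in which $X$ and $Y$ are arbitrary.

\begin{Theorem}\label{thm_basic}
For spaces $X,Y$ over $\R^n$ and $0<\rho\leq1$,
\[
\int_{\G}b_{X\oplus gY}(\rho B\setminus\{0\})\,dg\leq C\rho\liminf_{\delta\to0}\m_\delta(X)\m_\delta(Y).
\]
\end{Theorem}

We first treat the directions near $e_n$. Fix $0<\delta\leq\frac12$ and write $\Lambda=\Lambda_\delta$. Let $\Lambda^u$ be the rotated cap with axis $u$, and let
\[
I_X(u):=\int_{\R^n}b_X(z+\Lambda^u)\,dz .
\]
The mean of $I_X$ over the sphere is $\delta^{n+1}\m_\delta(X)$.

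Write $z=(z',z_n)$, and let $\Xi:=\{\xi\in\R^{n-1}:|\xi|\leq\delta/4\}$ and $\hat\xi:=(\xi,1)$. For a locally compact space $Z$ over $\R^n$ and continuous functions $f'\leq f$ on $\Xi$, put
\begin{align*}
Z\langle f\rangle&:=\{(p,\xi)\in Z\times\Xi:\bar p\cdot\hat\xi\leq f(\xi)\},\\
P_t(Z;f',f)&:=H_c\big(Z\langle f+t\rangle\setminus Z\langle f'+t\rangle\big).
\end{align*}
For $\eta\geq0$, inclusion of pairs gives a \emph{shift map} $P_\eta\to P_0$.

\begin{Lemma}\label{lemma_local}
Let $f'\leq f\leq f'+\delta^2/2$ be $C\delta$-Lipschitz functions on $\Xi$ which agree on $\partial\Xi$ and are semialgebraic of complexity at most $C$. Let $\eta=c\delta^2$, and let $r(z)$ be the rank of the shift map $P_\eta\to P_0$ for $(X\oplus(Y+z);f',f)$. Then
\[
\int_{\R^n}r(z)\,dz\leq C\delta^{-n-1}I_X(e_n)I_Y(e_n).
\]
\end{Lemma}

\proof
\emph{Step 1: inserting two caps.} For a convex body $K$, the projection $(Z\ominus K)\langle f\rangle\to Z\langle f+h_K(\hat\xi)\rangle$ is a proper surjection with convex fibers. Apply this to $B$ and to $B':=B\setminus\Lambda$. Put $w:=|\hat\xi|$ and $w':=h_{B'}(\hat\xi)$. The exact sequence of the pair $(B,B')$ becomes
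\[
P_t(Z\ominus\Lambda;f'-w,f-w)\to P_t(Z;f',f)\to P_t(Z;f'-w+w',f-w+w').
\]
The value $w'$ is attained on the rim of the cap, whose radius is less than $\sqrt2\delta$. Hence $w'\leq1-\delta^2+\sqrt2\delta^2/4$, and $w-w'\geq\delta^2/2\geq f-f'$. Thus $f-w+w'\leq f'$, and the second map, which is induced by an inclusion of pairs, vanishes. So the first map is onto, and it commutes with shifts.

We use this twice. With $F=f-2w$ and $F'=f'-2w$, it follows that $r(0)$ is at most the rank of the shift map for $((X\ominus\Lambda)\oplus(Y\ominus\Lambda);F',F)$.

\emph{Step 2: discretization.} Let $D':=\{z_n\leq1-\delta^2\}$ and $D:=D'\cup\Lambda$. Both sets are subgraphs of $2\delta$-Lipschitz functions. For $\mathbf z=(z_1,z_2)\in\R^{2n}$ and $\mathbf t=(t_1,t_2,t_3)$, define
\[
A^{\mathbf t}(\mathbf z):=X[z_1+t_1e_n+D]\times Y[z_2+t_2e_n+D]\times\{\xi\in\Xi:(z_1+z_2)\cdot\hat\xi\leq F(\xi)+t_3\}.
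\]
Let $A'^{\mathbf t}(\mathbf z)$ be the union of the three subsets obtained by priming $D$ or $F$ in one factor. These pairs increase with $\mathbf t$. Let $\mathcal A^{\mathbf t}$ be the closed pair in $\R^{2n}\times X\times Y\times\Xi$ which has these fibers over $\mathbf z$. We abbreviate $(t,t,t)$ by $t$.

The shift map from Step 1 is induced by the inclusion $\mathcal A^0\subset\mathcal A^{(0,0,\eta)}$. The translations $z_i\mapsto z_i+se_n$, $0\leq s\leq\eta/3$, map $\mathcal A^0$ into $\mathcal A^{(0,0,\eta)}$. The last of them maps $\mathcal A^{\eta/3}$ onto $\mathcal A^{(0,0,\eta)}$. By homotopy invariance, the shift map has the same rank as the map induced by $\mathcal A^0\subset\mathcal A^{\eta/3}$.

Divide each copy of $\R^n$ by a grid of boxes with $n-1$ sides of length $\kappa\delta$ and last side of length $\kappa\delta^2$. Put $\eta':=\eta/(6n+6)$. For a small constant $\kappa$, the pair $(A^t,A'^t)(\mathbf z)$ is contained in $(A^{t+\eta'},A'^{t+\eta'})(\tilde{\mathbf z})$ whenever $\mathbf z,\tilde{\mathbf z}$ lie in one closed box of $\R^{2n}$. For an open cell $Q$ of the grid, of any dimension, let $\mathbf z_Q$ be its center and $t_Q:=(1+\operatorname{codim}Q)\eta'$. Put
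\[
\mathcal B:=\bigcup_Q Q\times(A^{t_Q},A'^{t_Q})(\mathbf z_Q).
\]
The fiber over a cell is contained in the fibers over its faces, so $\mathcal B$ is a closed pair. Moreover $\mathcal A^0\subset\mathcal B\subset\mathcal A^{\eta/3}$. Hence $r(0)$ is at most the dimension of the cohomology of $\mathcal B$. Filtering by skeleta and using the K\"unneth formula, we get
\[
r(0)\leq\sum_Q b_X(z_{1}+t_Qe_n+\Lambda)\;b_Y(z_{2}+t_Qe_n+\Lambda)\;d(z_{1}+z_{2}-t_Qe_n),
\]
where $(z_1,z_2)=\mathbf z_Q$ and $d(z):=b(\{\xi\in\Xi:F'(\xi)<z\cdot\hat\xi\leq F(\xi)\})$.

This holds for every translate of the grid. Averaging over these translates turns the sum over each of the $2^{2n}$ types of cells into $C\delta^{-2n-2}$ times an integral over $\R^{2n}$. Now replace $Y$ by $Y+z$ and integrate over $z$. The result is
\[
\int r(z)\,dz\leq C\delta^{-2n-2}I_X(e_n)I_Y(e_n)\int d(z)\,dz .
\]

\emph{Step 3: the third factor.} Semialgebraic sets of bounded complexity have bounded Betti numbers, so $d\leq C$. The functions $F,F'$ are $C\delta$-Lipschitz. Suppose that $|z'|>C\delta$. On each chord of $\Xi$ parallel to $z'$, the functions $z\cdot\hat\xi-F$ and $z\cdot\hat\xi-F'$ are strictly increasing and agree at the ends. So the set defining $d(z)$ meets each chord in a half-open interval or not at all, and $d(z)=0$. If $|z'|\leq C\delta$ and $|z_n-F(0)|>C\delta^2$, the set is empty. Thus $\int d\leq C\delta^{n+1}$.
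\endproof

\proof[Proof of Theorem \ref{thm_basic}]
Let $Z=X\oplus gY$ and $\eps=\delta^2/8$. Let $r_\eps$ be as in Lemma \ref{lemma_bars}, for the function $|\bar p|$ on $Z$. By that lemma and Fatou's lemma, it suffices to prove
\begin{equation}\label{eq_goal}
\int_{\G}r_\eps(t)\,dg\leq C\delta^2\m_\delta(X)\m_\delta(Y),\qquad 0\leq t\leq1 .
\end{equation}

For continuous functions $h'\leq h$ on $S^{n-1}$ let
\[
Z(h',h):=\{(p,u)\in Z\times S^{n-1}:h'(u)<u\cdot\bar p\leq h(u)\}.
\]
Let $\rk_\eta(h',h)$ be the rank of $H_c(Z(h'+\eta,h+\eta))\to H_c(Z(h',h))$. For a constant $s\geq0$, the set $\{u:u\cdot\bar p>s\}$ is an open disc if $|\bar p|>s$, and is empty otherwise. So for constants $0\leq s'\leq s$, integration over the fibers identifies $H_c(Z(s',s))$ with $H_c(Z[sB\setminus s'B])$, up to a shift of degree and compatibly with inclusions. Hence $r_\eps(t)=\rk_\eps(t,t+2\eps)$.

Choose a maximal $\delta/20$-separated set $\{u_a\}$ in $S^{n-1}$. It has at most $C\delta^{1-n}$ points. Divide it into $J=J(n)$ classes, in each of which the mutual distances exceed $\delta$. Let $\theta_a(u)$ be the piecewise linear function of $|u-u_a|$ which equals $1$ up to $\delta/20$ and $0$ from $\delta/10$ on. Put $h_0:=t$, and let $h_l$ be $t$ plus $2\eps$ times the maximum of the $\theta_a$ in the first $l$ classes. Then $h_J=t+2\eps$.

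Given exact sequences $U_i\to V_i\to W_i$ and compatible maps from index $2$ to $1$ to $0$, one has $\rk(V_2\to V_0)\leq\rk(W_2\to W_1)+\rk(U_1\to U_0)$. Applying this repeatedly to exact sequences of triples gives, with $\eta=\eps/J$,
\[
r_\eps(t)\leq\sum_{l=1}^J\rk_\eta\big(h_{l-1}+(J-l)\eta,\;h_l+(J-l)\eta\big).
\]
The $l$-th term is a sum over the points $u_a$ of the $l$-th class, since $h_{l-1}=h_l$ outside disjoint neighborhoods of these points. Rotate $u_a$ to $e_n$ and write $u=\hat\xi/|\hat\xi|$. Multiplying the two functions by $|\hat\xi|$ gives functions $f',f$ as in Lemma \ref{lemma_local}. The shift by $\eta$ becomes the shift by $\eta|\hat\xi|$, which factors through the shift by $\eta$. Hence, for $g=(k,z)$,
\[
\int_{\R^n}r_\eps(t)\,dz\leq C\delta^{-n-1}\sum_aI_X(u_a)I_Y(k^{-1}u_a).
\]
Integrate over $k\in G$. Then average over all rotations of the set $\{u_a\}$, on which the left hand side does not depend. We obtain the bound $C\delta^{-n-1}\delta^{1-n}\delta^{2n+2}\m_\delta(X)\m_\delta(Y)$, which is \eqref{eq_goal}.
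\endproof

\section{Generic sums and intersections}

Let $B^\delta$ be the convex body obtained from $B$ by removing at least $c\delta^{1-n}$ rotated copies of $\Lambda_\delta$ with disjoint closures. Then $(1-\delta^2)B\subset B^\delta\subset B$. Since $b$ is additive over the removed caps,
\begin{equation}\label{eq_caps}
\m_\delta(X)\leq C\delta^{-2}\int_{\G}b_X\big(g(B\setminus B^\delta)\big)\,dg .
\end{equation}
If $X$ is a convex body, the integrand is $1$ when $X$ meets $gB$ but not $gB^\delta$, and $0$ otherwise. Steiner's formula then gives $\m_\delta(X)\leq C$ for all $\delta$.

\begin{Proposition}\label{prop_lip}
Let $X$ be a space over $\R^n$, and let $K'\subset K\subset K'_\rho$ be convex bodies. Then
\[
\int_{\G}b_X\big(g(K\setminus K')\big)\,dg\leq C\rho\,\m(X),\qquad \int_{\G}b_X(gK)\,dg\leq C\m(X).
\]
In particular $\m_\delta(X)\leq C\m(X)$ for all $\delta\leq\frac12$.
\end{Proposition}

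\proof
By subdividing we may assume $\rho\leq1$. By \eqref{eq_mink}, $b_X(g(K_\rho\setminus K))=b_{X\ominus gK}(\rho B\setminus\{0\})$. So Theorem \ref{thm_basic} bounds the integral of this function by $C\rho\,\m(X)$, and the same holds for $K'$. Now apply \eqref{eq_four} to $K'\subset K\subset K'_\rho\subset K_\rho$.

For the second inequality, choose a vector $v$ so long that no motion of $K$ and $K+v$ makes both meet the image of $X$. Let $L$ be the convex hull of $K\cup(K+v)$. Then $b_X(gK)\leq b_X(g(L\setminus K))+b_X(g(L\setminus(K+v)))$, and the first inequality applies. The last assertion follows from \eqref{eq_caps}.
\endproof

From now on we may write $\m(X)\m(Y)$ on the right hand side of Theorem \ref{thm_basic}.

\begin{Lemma}\label{lemma_convex}
For a space $X$ over $\R^n$ and a convex body $K$,
\[
\int_G\m(X\ominus kK)\,dk\leq C\m(X),\qquad\int_{\G}\m(X[gK])\,dg\leq C\m(X).
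\]
\end{Lemma}

\proof
Put $\eps=\delta^2$. In both cases we use \eqref{eq_caps} and Fatou's lemma. For the first inequality, use \eqref{eq_mink} and apply Proposition \ref{prop_lip} to the pairs $B^\delta+kK\subset B+kK$.

For the second one, we apply Proposition \ref{prop_lip} to the pairs $K\cap gB^\delta\subset K\cap gB$. Let $\Delta(g)$ be the Hausdorff distance of these two bodies. We set $\Delta(g)=1$ if only the smaller one is empty, and $\Delta(g)=0$ if both are. It remains to show that $\int\Delta\,dg\leq C\eps$.

Place the origin at the center of $gB$. Let $q$ be the point of $K$ nearest to it, and put $a:=1-|q|$. If $a<0$ then $\Delta=0$, and always $\Delta\leq2$. Suppose that $a\geq4\eps$. Let $p\in K\cap gB$ and $\ell=|p-q|$. For $t=2\eps/(a+\ell^2/2)\leq\frac12$ we have
\[
|(1-t)p+tq|^2\leq1-ta-t(1-t)\ell^2\leq1-2\eps .
\]
So this point lies in $K\cap gB^\delta$, at distance $t\ell\leq2\eps/\sqrt a$ from $p$. Thus $\Delta\leq2\eps/\sqrt a$. By Steiner's formula, the distribution of $a$ has a bounded density on $[0,1)$ and a bounded atom at $1$. The claim follows.
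\endproof

\begin{Proposition}\label{prop_closed}
For compact sets $X,Y\subset\R^n$,
\[
\int_G\m(X\ominus kY)\,dk\leq C\m(X)\m(Y),\qquad\int_{\G}\m(X\cap gY)\,dg\leq C\m(X)\m(Y).
\]
\end{Proposition}

\proof
Again put $\eps=\delta^2$, and let $K$ stand for either $B$ or $B^\delta$. By \eqref{eq_caps}, \eqref{eq_four}, \eqref{eq_mink} and Fatou's lemma, the first inequality follows once we know that
\[
\int_G\int_{\G}b_{X\ominus kY\ominus gK}(\eps B\setminus\{0\})\,dg\,dk\leq C\eps\,\m(X)\m(Y).
\]
After a change of variables, the space in the integrand is $X\ominus g(Y\oplus kK)$. So this estimate follows from Theorem \ref{thm_basic} and Lemma \ref{lemma_convex}.

For the second inequality let $g,h\in\G$, and put
\[
S_K(r,r'):=\{(x,y)\in X\times gY:(x+rB)\cap(y+r'B)\cap hK\neq\emptyset\}.
\]
Then $S_K(0,0)\cong X\cap gY\cap hK$, and
\[
S_{B^\delta}(0,0)\subset S_B(0,0)\subset S_{B^\delta}(\eps,\eps)\subset S_B(\eps,\eps).
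\]
By \eqref{eq_caps} and \eqref{eq_four}, it suffices to bound the integrals over $(g,h)$ of
\[
b\big(S_K(\eps,\eps)\setminus S_K(\eps,0)\big)\quad\text{and}\quad b\big(S_K(\eps,0)\setminus S_K(0,0)\big)
\]
by $C\eps\,\m(X)\m(Y)$. Let $X':=(X\ominus\eps B)[hK]$. The projection $(X'\ominus gY)[r'B]\to S_K(\eps,r')$ is onto and has convex fibers. So the first quantity equals $b_{X'\ominus gY}(\eps B\setminus\{0\})$. By Theorem \ref{thm_basic}, its integral over $g$ is at most $C\eps\,\m(X')\m(Y)$. Both parts of Lemma \ref{lemma_convex} together give $\int\m(X')\,dh\leq C\m(X)$.

In the same way, the second quantity equals $b_{X\ominus gY'}(\eps B\setminus\{0\})$ with $Y'=Y\cap g^{-1}hK$. We integrate it first over $g$, keeping $g^{-1}h$ fixed, and conclude as before.
\endproof

\section{The normal cycle}

In this section $G=\SO(n)$, and $X$ is a space over $\R^n$ with $\m(X)<\infty$. By Proposition \ref{prop_lip}, the map $K\mapsto\big(g\mapsto\chi(X[gK])\big)$ takes values in $L^1(\G)$. It is Lipschitz on bounded families of convex bodies, as one sees by comparing two bodies with their convex hull. By the Mayer--Vietoris sequence it is a valuation.

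We use the following theorem of Alesker \cite[Sections 2 and 5]{alesker1}. A continuous valuation $\nu$ on convex bodies is called \emph{quasi-smooth} if $(t,x)\mapsto\nu(tK+x)$ belongs to $C^n([0,1]\times\R^n)$ and depends continuously on $K$. Such valuations form a Fr\'echet space on which the affine group acts. The smooth vectors of this representation are exactly the elements of $\mathcal V$.

\begin{Lemma}\label{lemma_smooth}
For $\varsigma\in C_c^\infty(\mathrm{GL}(n)\times\R^n)$, the valuation
\[
\nu_\varsigma(K):=\int\varsigma(A,z)\,\chi(X[AK+z])\,dA\,dz
\]
is smooth.
\end{Lemma}

\proof
Use the polar decomposition of $A$. It shows that $\nu_\varsigma$ is a continuous valuation, and that $|\nu_\varsigma(K)|$ is bounded by a constant times $\sup|\varsigma|$. Here $K$ and $A$ range over compact sets, and then only the points $z$ in a fixed cube matter.

By Jackson's theorem there are functions $\varsigma_d$, polynomial of degree at most $d$ in $z$, which approximate $\varsigma$ on this cube with an error $O(d^{-N}\|\varsigma\|_{C^N})$. The continuous valuation $\nu_{\varsigma_d}$ is polynomial of degree at most $d$ under translations. By the theorem of Khovanskii and Pukhlikov \cite{kp}, $\nu_{\varsigma_d}(tK+x)$ is a polynomial in $t\geq0$ and $x$, of degree at most $n+d$ in each variable. Let $t\in[0,1]$, and let $x$ range over a cube. By Markov's inequality, the $C^n$-norm of $(\nu_{\varsigma_{2d}}-\nu_{\varsigma_d})(tK+x)$ is $O(d^{2n-N}\|\varsigma\|_{C^N})$.

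Summing over $d=2^i$, with $N>2n$, we see that $\nu_\varsigma$ is quasi-smooth and depends continuously on $\varsigma$. The affine group acts on $\nu_\varsigma$ through its smooth action on $\varsigma$. So $\nu_\varsigma$ is a smooth vector.
\endproof

\begin{Proposition}\label{prop_current}
There is a unique Legendrian cycle $T$ such that
\begin{equation}\label{eq_T}
\int_{\G}\sigma(g)\chi(X[gK])\,dg=\nu_\sigma^K(T)
\end{equation}
for all convex bodies $K$ and all $\sigma\in C_c^\infty(\G)$. Its mass is at most $C\m(X)$.
\end{Proposition}

\proof
Uniqueness follows from Lemma \ref{lemma_phi}(5). Let $\varsigma_j(A,z)=\varsigma_j'(A)\varsigma_j''(z)$ be probability densities which concentrate at the identity, with $\varsigma_j'$ invariant under conjugation by $\SO(n)$. Put $\nu_j:=\nu_{\varsigma_j}$. For $g=(k,y)$ we have
\begin{equation}\label{eq_nuj}
\nu_j(gK)=\int\varsigma_j(A,z)\,\chi\big(X[kAK+kAk^{-1}y+z]\big)\,dA\,dz .
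\end{equation}
The map $(k,y)\mapsto(k,kAk^{-1}y+z)$ has constant Jacobian and tends to the identity. Together with the Lipschitz property, this shows that $\nu_j(gK)\to\chi(X[gK])$ in $L^1(\G)$.

Represent $\nu_j$ by a form $\omega_j$ such that $d\omega_j$ is a multiple of $\alpha$. The form $d\omega_j$ vanishes outside a fixed compact set, since $\nu_j$ vanishes on bodies far from the image of $X$. Let $s(x,u)=(x,-u)$. For round $K$, the fiber of $p_K$ over $z$ is the image of $N(z-K)$ under $s$. So $\nu_j(z-K)$ is, up to a universal sign, the fiber integral of $s^*\omega_j$. Hence $T_j:=\pm s^*d\omega_j$ is a smooth Legendrian cycle whose function $\phi_K$ is $z\mapsto\nu_j(z-K)$. Denote its measures by $\gamma^j_K$.

We now bound the mass of $T_j$. Let $K$ be round, and let $0\leq\psi_i\leq1$ be finitely many smooth functions on the sphere with disjoint supports. For small $t>0$, let $K^{t,i}$ and $K^t$ be the bodies with support functions $h_K+t\psi_i$ and $h_K+t\sum\psi_i$. For $x\notin K$ the set $\{u:u\cdot x>h_K(u)\}$ is connected. Therefore $K^t\setminus K$ is the disjoint union of the relatively closed sets $K^{t,i}\setminus K$, and $b_X$ is additive over them. By \eqref{eq_nuj} and Proposition \ref{prop_lip},
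\[
\sum_i\int_G\int_{\R^n}\big|\nu_j(z-kK^{t,i})-\nu_j(z-kK)\big|\,dz\,dk\leq Ct\,\m(X).
\]
Divide by $t$ and let $t\to0$. Lemma \ref{lemma_phi}(2) gives
\[
\sum_i\int_G\big\|p_{kK*}\big((\psi_i\circ k^{-1})\,\gamma^j_{kK}\big)\big\|\,dk\leq C\m(X).
\]
In the coordinates $(p_{kK},u)$, the measure $\gamma^j_{kK}$ has a continuous density. Let the $\psi_i$ approximate the indicator functions of finer and finer partitions of the sphere. We obtain $\int_G\|\gamma^j_{kK}\|\,dk\leq C\m(X)$.

By Lemma \ref{lemma_phi}(3) and compactness, there are finitely many round bodies $K_i$ such that the mass of every Legendrian cycle is at most $C\sum_i\|\gamma_{kK_i}\|$, for each $k\in G$. So the mass of $T_j$ is at most $C\m(X)$.

Let $T$ be a weak limit of a subsequence. By Lemma \ref{lemma_phi}(4), equation \eqref{eq_T} holds for round $K$. Both sides are continuous in $K$, so it holds in general.
\endproof

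\begin{Proposition}\label{prop_integral}
The cycle $T$ is integral.
\end{Proposition}

\proof
Let $K$ be round. By \eqref{eq_T} and Lemma \ref{lemma_phi}(4), the function $\phi_{kK}$ is integer valued for almost all $k$. By Lemma \ref{lemma_phi}(2) it depends continuously on $k$ in $L^1$. Hence $\phi_K$ is integer valued for \emph{every} round $K$. This is all that we use.

\emph{Step 1: positive density.} Let $q=(x_0,u_0)$ be a point of the support which is a Lebesgue point of the polar vector of $T$ with respect to $\|T\|$. Write $U_\delta$ for the ball of radius $\delta$ about $q$. We also assume that $\delta^{1-2n}\|T\|(U_\delta)$ does not tend to $0$. Almost all points have these properties. We may take $u_0=e_n$. By Lemma \ref{lemma_phi}(3), there is a round $K$ such that the density $a$ of $\gamma_K$ with respect to $\|T\|$ at $q$ is not zero. In this step, constants may depend on $q$ and $K$.

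Let $\psi(u):=\kappa\delta^2\theta(|u-u_0|/\delta)$, where $\theta\geq0$ is a fixed smooth cutoff, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For small $\kappa$ and $0\leq t\leq 1$, the functions $h_K+t\psi$ define round bodies $K^t$. We have $\varkappa_{K^t}=\varkappa_K+O(\kappa)$ and $p_{K^t}=p_K+O(\kappa\delta)$. Put $\phi:=\phi_{K^1}-\phi_{K^0}$.

Choose a cutoff $0\leq\zeta\leq1$ on $\R^n$ with $|\nabla\zeta|\leq C/\delta$, which equals $1$ on all the sets $p_{K^t}(U_\delta)$ and is supported in a ball of radius $C\delta$. There is $\lambda>1$, independent of $\kappa$ and $\delta$, such that $U_{\lambda\delta}$ contains all points $(x,u)$ with $|u-u_0|\leq2\delta$ which some $p_{K^t}$ maps to the support of $\zeta$. Put $M:=\|T\|(U_{\lambda\delta})$. By the choice of $q$, there is a sequence $\delta\to0$ along which $M\leq\lambda^{2n}\|T\|(U_\delta)$.

Let $n'=n/(n-1)$. Along this sequence, Lemma \ref{lemma_phi}(2) gives
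\[
\Big|\int\zeta^{n'}\phi\Big|\geq\kappa\delta^2\big(|a|\lambda^{-2n}-C\kappa-o(1)\big)M\geq c\,\delta^2M,
\]
once $\kappa$ has been fixed small enough. It also gives $\int_{\operatorname{spt}\zeta}|\phi|\leq C\delta^2M$. In the formula for $D\phi$ from Lemma \ref{lemma_phi}(1), the contributions of $|u-u_0|>2\delta$ cancel. On the remaining set $|u_i|\leq2\delta$ for $i<n$. Hence
\[
\|\partial_n(\zeta\phi)\|\leq CM,\qquad\|\partial_i(\zeta\phi)\|\leq C\delta M\quad(i<n).
\]
Since $\phi$ is integer valued, $|\phi|\leq|\phi|^{n'}$. Gagliardo's inequality now yields
\[
c\,\delta^2M\leq\int|\zeta\phi|^{n'}\leq\prod_{i=1}^n\|\partial_i(\zeta\phi)\|^{1/(n-1)}\leq C\delta M^{n'} .
\]
Thus $M\geq c\,\delta^{n-1}$. So the upper $(n-1)$-density of $\|T\|$ is positive almost everywhere. A normal current with this property is rectifiable, with real multiplicity \cite[Theorem 32.1]{simon}. Let $\Sigma$ be the rectifiable set carrying $T$, and let $\vartheta$ be the multiplicity.

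\emph{Step 2: integer multiplicity.} Let $P(r,x,u):=(r,x+ru)$. In the slab $1<r<2$, the current $P_*((1,2)\times T)$ is, up to sign, the boundary of the integer valued BV function $(r,z)\mapsto\phi_{rB}(z)$. So it has integer multiplicities.

Almost all tangent planes of $\Sigma$ are Lagrangian in $u^\perp\oplus u^\perp$. On such a plane $\det(dx+\sqrt{-1}\,du)\neq0$, so $\det(dx+r\,du)$ vanishes for only finitely many $r$. Hence the Jacobian of $P$ on $(1,2)\times\Sigma$ is non-zero almost everywhere. The image of the tangent plane at $(r,x,u)$ is orthogonal to $(-1,u)$. Since the image of $P$ is rectifiable, its approximate tangent plane determines $u$, and then $x$, at almost every point. So $P$ is injective off a null set, and the multiplicity of the image is $\pm\vartheta$. Thus $\vartheta$ is integer valued.
\endproof

\proof[Proof of Theorem \ref{mainthm_cycle}]
We prove the theorem for spaces over $\R^n$. It only remains to verify \eqref{eq_half} for $N(X):=T$. For $f\in C_c^\infty(S^{n-1}\times\R)$ consider the valuation
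\[
\mu(P):=\int f(u,t)\,\chi(P\cap\{x:u\cdot x\geq t\})\,du\,dt .
\]
It is represented by the form $\big(\int_{-\infty}^{u\cdot x}f(u,t)\,dt\big)\,du$. Hence $\mu(T)$ is the integral of $f$ against the right hand side of \eqref{eq_half}.

Fix a ball containing the image of $X$ and $\pi(\operatorname{spt}T)$. Let $K$ be a large cube. Choose $\sigma$ supported on motions $g$ for which $gK$ coincides, inside the ball, with the half-space bounded by one fixed facet. We can do this so that $\sigma\,dg$ is mapped to $f\,du\,dt$. Then $\mu=\nu_\sigma^K$ inside the ball. By \eqref{eq_T}, $\mu(T)$ is also the integral of $f$ against the left hand side of \eqref{eq_half}.
\endproof

We write $\mu(X):=\mu(N(X))$ for $\mu\in\mathcal V$. Taking $K=\{0\}$ in \eqref{eq_T} gives
\begin{equation}\label{eq_point}
\int\chi(X[\{z\}])\,d\theta=N(X)(\pi^*\theta),\qquad\theta\in\Omega^{n-1}(\R^n).
\end{equation}
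For a subset $X\subset\R^n$ this says that $\pi_*N(X)=\partial[X]$. So the notation agrees with the definition of curvature measures by pairs $(\omega,\eta)$.

\section{Kinematic formulas}

Let $G$ be arbitrary again, and let $X,Y\subset\R^n$ have finite total curvature.

\begin{Lemma}\label{lemma_sum}
For almost all $k\in G$ we have $N(X\ominus kY)=N(X)*kN(-Y)$.
\end{Lemma}

\proof
By Proposition \ref{prop_closed}, the left hand side exists for almost all $k$. By \eqref{eq_conv} and the uniqueness theorem, it suffices to show that $E_{N(X\oplus Y)}=E_{N(X)}*E_{N(Y)}$ whenever the three cycles exist.

Apply Proposition \ref{prop_lip} to a large cube, one facet of which is moved by $2\eps$. This gives
\[
\int_{S^{n-1}}\int_\R b_X(\{x:t<u\cdot x\leq t+2\eps\})\,dt\,du\leq C\eps\,\m(X).
\]
Put $X_t:=\{x\in X:f(x)\leq t\}$, where $f(x)=-u\cdot x$. By Fatou's lemma and Lemma \ref{lemma_bars}, for almost all $u$ the sums $\sum_ib(X_{t_i}\setminus X_{t_{i-1}})$ are bounded over all finite increasing sequences $(t_i)$. Fix such a $u$. Then all $b(X_t)$ are finite. Moreover, there is a finite set $\Gamma_X$ such that $H_c(X_t\setminus X_s)=0$ whenever $[s,t]$ misses $\Gamma_X$. We may assume the same for $Y$.

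Let $t\notin\Gamma_X+\Gamma_Y$ and $W:=\{(x,y)\in X\times Y:f(x)+f(y)\leq t\}$. Choose $s_0<\cdots<s_N$ with $f(X)\subset(s_0,s_N]$, so that for each $i$ either $[s_{i-1},s_i]$ misses $\Gamma_X$ or $t-[s_{i-1},s_i]$ misses $\Gamma_Y$. Let $W_i$ be the part of $W$ where $s_{i-1}<f(x)\leq s_i$. It contains the closed subset $W_i':=(X_{s_i}\setminus X_{s_{i-1}})\times Y_{t-s_i}$.

In the first case, the fibers of $W_i$ and $W_i'$ over $Y$ have $H_c=0$. In the second case, the fibers of $W_i\setminus W_i'$ over $X$ have $H_c=0$. In both cases $H_c(W_i)\cong H_c(W_i')$. Hence
\[
\chi(W)=\sum_i\big(\chi(X_{s_i})-\chi(X_{s_{i-1}})\big)\chi(Y_{t-s_i}).
\]
In view of \eqref{eq_half}, this is the required convolution formula.
\endproof

The fiber of $X\ominus kY$ over $z$ is $X\cap(kY+z)$. So Lemma \ref{lemma_sum}, \eqref{eq_point} and \eqref{eq_Omega} give
\begin{equation}\label{eq_principal}
\int_{\G}\sigma(g)\chi(X\cap gY)\,dg=(N(X)\times N(-Y))(\Omega_\sigma)=:\nu_\sigma^Y(X).
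\end{equation}
Here $\nu_\sigma^Y$ is a smooth valuation which depends continuously on $\sigma$. For convex $Y$ it is the valuation defined earlier.

\begin{Proposition}\label{prop_product}
For all $\mu\in\mathcal V$ and $\sigma\in C_c^\infty(\G)$,
\[
\int_{\G}\sigma(g)\,\mu(X\cap gY)\,dg=(\nu_\sigma^Y\cdot\mu)(X).
\]
\end{Proposition}

\proof
By Proposition \ref{prop_closed}, the mass of $N(X\cap gY)$ is bounded by an integrable function of $g$. So both sides are continuous in $\mu$. By Lemma \ref{lemma_phi}(5) we may take $\mu=\nu_{\sigma'}^L$ with $L$ convex; this also shows that the integrand is measurable. By \eqref{eq_principal}, the left hand side is then
\begin{equation}\label{eq_triple}
\int_{\G}\int_{\G}\sigma(g)\sigma'(h)\,\chi(X\cap gY\cap hL)\,dh\,dg .
\end{equation}
This integral converges absolutely by Propositions \ref{prop_lip} and \ref{prop_closed}.

Suppose first that $Y$ is convex. Put $\sigma_h(g):=\sigma(g)\sigma'(gh)$. Then \eqref{eq_triple} is the value at $X$ of the smooth valuation $\int\nu_{\sigma_h}^{Y\cap hL}\,dh$. By \eqref{eq_product}, this valuation agrees with $\nu_\sigma^Y\cdot\nu_{\sigma'}^L$ on convex bodies, so the two are equal. This proves the proposition for convex $Y$ and all $\mu$.

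For general $Y$, integrate first over $g$ in \eqref{eq_triple}. By \eqref{eq_principal} and the convex case, we get
\[
\int_{\G}\sigma'(h)\,\nu_\sigma^Y(X\cap hL)\,dh=(\nu_{\sigma'}^L\cdot\nu_\sigma^Y)(X). \qedhere
\]
\endproof

\proof[Proof of Theorem \ref{mainthm_kin}]
The inequality is part of Proposition \ref{prop_closed}. For $f_1,f_2\in C_c^\infty(\R^n)$ put
\[
F(X,Y):=\int_{\G}\Phi_j\big(X\cap gY,\;f_1\cdot(f_2\circ g^{-1})\big)\,dg .
\]
The function $f_1(x)f_2(g^{-1}x)$ is smooth and compactly supported on $\R^n\times\G$. So it is the sum of a series $\sum_i\varphi_i(x)\sigma_i(g)$ of smooth functions with supports in fixed compact sets, which converges absolutely in every $C^N$-norm. By Proposition \ref{prop_product}, $F(X,Y)$ is the value at $X$ of the smooth valuation $\sum_i\nu_{\sigma_i}^Y\cdot\Phi_j(\cdot,\varphi_i)$. Since $\Phi_j$ is invariant and $\G$ is unimodular, $F$ is also a smooth valuation in $Y$ for fixed $X$.

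The same two statements hold for $\sum c^j_{k,l}\Phi_k(X,f_1)\Phi_l(Y,f_2)$. The two expressions agree when $X$ and $Y$ are convex. A smooth valuation is determined by its values on convex bodies. So they agree for all $X$ and convex $Y$, and then for all $X$ and $Y$. Finally, the mass of $N(X\cap gY)$ is integrable in $g$. So the monotone class theorem allows us to replace $f_1,f_2$ by indicator functions of Borel sets.
\endproof

\section{Examples}

\proof[Proof of Theorem \ref{mainthm_examples}]
Let $D$ be a smooth compact domain, let $K$ be round, and let $0<\rho\leq1$. For $g=(k,z)$ we apply Morse theory to the distance from $gK$ on the manifold with boundary $D$. The topology of the sublevel sets changes only at points $x\in\partial D$ where the gradient is opposite to the outer normal $u$ of $D$. These points, together with their levels $r$, are the preimages of $z$ under the map
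\[
\partial D\times(0,\rho)\to\R^n,\qquad(x,r)\mapsto x+\nabla h_{-kK}(u)+ru .
\]
For almost all $z$, the corresponding critical points are non-degenerate, and there are none at the levels $0$ and $\rho$. Then their number bounds $b(D\cap g(K_\rho\setminus K))$.

Let $S$ be the shape operator of $\partial D$, and let $A:=D^2h_{-kK}(u)+r$ on $u^\perp$. By the Cauchy--Binet formula, the Jacobian of the map satisfies
\[
|\det(1+AS)|\leq\det(1+S^2)^{1/2}\det(1+A).
\]
The mean of $\det(1+A)$ over $k$ is a constant times the surface area of $K_{1+r}$. By the area formula,
\[
\int_{\G}b\big(D\cap g(K_\rho\setminus K)\big)\,dg\leq C\rho\,\tau(D).
\]

Now approximate an arbitrary convex body $K$ by a decreasing sequence of round bodies. After slightly enlarging the $X_j$ and passing to a subsequence, we may also assume that they are smooth and still decrease to $X$. By continuity of cohomology and Fatou's lemma, the last inequality holds for $X$ and $K$, with $\liminf\tau(X_j)$ on the right. Take $K=B$ and $K=B^\delta$, and use \eqref{eq_four} and \eqref{eq_caps}. This gives $\m(X)\leq C\liminf\tau(X_j)$.

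It remains to find, in each of the three cases, arbitrarily small $C^2$ neighborhoods of $X$ with bounded $\tau$. Constants may now depend on $X$.

(1) By \cite{fpr}, a compact WDC set is the zero set of a proper function $f=f_1-f_2\geq0$, where $f_1,f_2$ are convex and the Clarke gradients of $f$ are bounded away from $0$ on some set $\{0<f<t_0\}$. We work in a large ball. Fix a small $t>0$, and let $\tilde f$ and $\tilde w$ be mollifications of $f$ and of $f_1+f_2+|x|^2$. If the mollification is fine enough, then $|\nabla\tilde f|\geq c$ on $\{t\leq\tilde f\leq2t\}$, with $c$ independent of $t$.

The matrix $W:=D^2\tilde w$ satisfies $W\geq1$ and $-W\leq D^2\tilde f\leq W$. So on the level sets in this region,
\[
\det(1+S^2)^{1/2}=|\det(1+\sqrt{-1}\,S)|\leq C\det(W|_{u^\perp})=C\cof W(u,u).
\]
Let $\varphi:=\min(\max(\tilde f,t),2t)-2t$. This function has compact support, and $|\varphi|\leq t$. The cofactor matrix of a Hessian is divergence free. The coarea formula and integration by parts give
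\begin{align*}
\int_t^{2t}\tau(\{\tilde f\leq s\})\,ds&\leq C\int\cof W(\nabla\varphi,\nabla\tilde f)\\
&=-C\int\varphi\,\operatorname{tr}(\cof W\,D^2\tilde f)\leq Ct\int_{\operatorname{spt}\varphi}\det W\leq Ct .
\end{align*}
The last step holds because $\nabla\tilde w$ is injective and uniformly bounded. Hence $\tau(\{\tilde f\leq s\})\leq C$ for some $s\in[t,2t]$.

(2) A compact definable set is the zero set of a proper definable $C^2$ function $f\geq0$ \cite{dries_miller}, and all small $t>0$ are regular values of $f$. The outer unit normal bundles of the domains $\{f\leq t\}$ form a bounded definable family. By uniform finiteness and the Cauchy--Crofton formula, their volumes $\tau(\{f\leq t\})$ are bounded.

(3) The radial function $\varrho$ is continuous by the Sobolev embedding. It is the limit in $W^{2,n-1}$ of smooth functions $\varrho_j>\varrho$. The outer unit normal bundle of the domain with radial function $\varrho_j$ is parametrized over $S^{n-1}$ by a map whose differential is bounded by $C(1+|\nabla\varrho_j|+|\nabla^2\varrho_j|)$. So its volume is bounded independently of $j$.
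\endproof

\end{document}
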